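\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\colim}{colim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Dcoh}{D^b_{\mathrm{coh}}}
\newcommand{\dtens}{\otimes^{\mathrm{L}}}
\newcommand{\sRHom}{\mathrm{R}\mathcal{H}om}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
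\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Tannaka duality for perfect complexes over arbitrary rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tannaka duality, perfect complexes, resolution property, algebraic stacks}
\subjclass[2020]{14A20, 14F08, 14L15, 18M25}

\begin{document}

\begin{abstract}
An affine groupoid scheme over a commutative ring can have too few representations on finitely generated projective modules to be recovered from them. We show that it always has enough representations on perfect complexes, provided that it is flat and of finite presentation. More precisely, on a quasi-compact algebraic stack with affine diagonal, every quasi-coherent sheaf of finite type is a quotient of a connective perfect complex, and every bounded below complex is a filtered colimit of perfect complexes. Nothing is assumed about the characteristic or the singularities, and the stabilizers can be arbitrary affine groups. It follows that every flat affine group or groupoid scheme of finite presentation, over any ring, can be reconstructed from its perfect representations.
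\end{abstract}

\maketitle

\section{Introduction}

An affine group scheme over a field is determined by its finite dimensional representations \cite{Saa72,Del90}, because the regular representation is assembled from finite dimensional pieces. Over a commutative ring these pieces are replaced by dualizable representations, and two questions arise for a flat affine group or groupoid scheme $G$.
\begin{enumerate}
\item Are all representations of $G$ assembled from dualizable ones?
\item Do the dualizable representations determine $G$?
\end{enumerate}

Sch\"appi made the link between them precise \cite[Theorem~1.3.2]{Sch13}. A Hopf algebra $H$ can be reconstructed if and only if the comodule $H$ is the colimit of the finitely generated projective comodules which map to it. He asked whether these comodules generate whenever $H$ is flat. In geometric language, (1) asks for the \emph{resolution property} of the classifying stack of $G$. This holds for group schemes over Dedekind rings \cite{Ser68} and in a number of other cases \cite{Tho87,Tot04,Gro17,BHM26}.

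We prove that both questions have a positive answer for every flat affine groupoid of finite presentation, over every ring, if ``dualizable'' is understood in the derived category.

\subsection{Motivating example}
The passage to complexes cannot be avoided. There is a normal separated surface with a class of infinite order in $H^2(-,\Gm)$, and the corresponding gerbe $X$ has affine diagonal \cite[Example~3.12]{EHKV01}. It is therefore presented by a smooth affine groupoid. Taking determinants shows that $\Gm$ acts trivially on every vector bundle on $X$, so vector bundles do not distinguish $X$ from the surface. On the other hand, To\"en proved that $X$ carries perfect complexes of weight one with full support \cite{Toe12}.

\subsection{Perfect complexes on stacks}
For schemes, the abundance of perfect complexes goes back to Thomason--Trobaugh \cite{TT90} and Lipman--Neeman \cite{LN07}. Hall and Rydh extended the theory to stacks with quasi-finite separated diagonal and to local quotient stacks in characteristic zero \cite{HR17}. Further classes are treated in \cite{AHHLR24,HLLP25}, and regular stacks in \cite{Hal22,Lan26}.

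These works construct \emph{compact} objects. Hall, Neeman and Rydh showed that the compact objects cannot generate as soon as a stabilizer in positive characteristic contains $\Ga$ \cite{HNR19}. This rules out most group schemes over rings in which some prime is not invertible. For such stacks, as far as we know, enough perfect complexes were available only in the presence of regularity or of the resolution property. Accordingly, the general Tannakian theorems of \cite{Lur04,BHL17,HR19,Ste23} use objects which are not dualizable, or assume compact generation.

\subsection{Discussion of results}
We write $D(X)$ for the stable $\infty$-category of quasi-coherent complexes on an algebraic stack $X$. Its dualizable objects are the perfect complexes, and they form the subcategory $\Perf(X)$. A complex is \emph{connective} if it lies in $D^{\leq 0}$.

The quasi-compact algebraic stacks with affine diagonal are exactly the stacks presented by commutative Hopf algebroids $(B,H)$ with $H$ flat and finitely presented over $B$. For such a stack, $\Perf(X)$ consists of the bounded complexes of $H$-comodules which are perfect over $B$.

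\begin{dfn}
A quasi-compact algebraic stack $X$ \emph{has enough perfect complexes} if the following holds for every closed subset $Z$ with quasi-compact complement and every $M\in D^+(X)$ supported on $Z$. The sheaf $H^0(M)$ is the sum of the images of the maps $H^0(P)\to H^0(M)$, where $P\to M$ runs through the morphisms from connective perfect complexes supported on $Z$.
\end{dfn}

\begin{thm}\label{MAIN}
Every quasi-compact algebraic stack with affine diagonal has enough perfect complexes.
\end{thm}

The first part of the next corollary, applied to the regular representation, is the derived form of Sch\"appi's criterion. We write $\Perf_Z(X)$ for the perfect complexes supported on $Z$.

\begin{cor}\label{COR}
Let $X$ be a quasi-compact algebraic stack with affine diagonal, and let $Z$ be a closed subset with quasi-compact complement.
\begin{enumerate}
\item[i)] Every $M\in D^+(X)$ supported on $Z$ is the colimit of the filtered diagram $\Perf_Z(X)/M\to D(X)$.
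\item[ii)] The set $Z$ is the support of a perfect complex.
\item[iii)] Suppose that $X$ is Noetherian. For every $F\in\Dcoh(X)$ supported on $Z$ and every $n$, there is a morphism $P\to F$ with $P\in\Perf_Z(X)$ whose cone lies in $D^{\leq -n}$.
\end{enumerate}
\end{cor}

\begin{thm}\label{TANNAKA}
Let $X$ be a quasi-compact algebraic stack with affine diagonal, and let $R$ be a commutative ring.
\begin{enumerate}
\item[i)] The functor $x\mapsto x^*$ from $X(R)$ to the space of exact symmetric monoidal functors $\Perf(X)\to\Perf(R)$ is fully faithful.
\item[ii)] If $X$ is Noetherian and $R$ is excellent, its essential image consists of the functors which preserve connective objects.
\end{enumerate}
\end{thm}

For example, let $G$ be a flat affine group scheme of finite presentation over any ring $R_0$. Then for every $R_0$-algebra $R$, the group $G(R)$ is the group of tensor automorphisms of the fiber functor $\Perf(BG)\to\Perf(R)$.

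Our construction gives no bound on the length of the complexes, and so it says nothing about the existence of vector bundles.

\subsection{Outline}
In Section~\ref{RECONSTRUCTION} we deduce Corollary~\ref{COR} and Theorem~\ref{TANNAKA} from Theorem~\ref{MAIN}. Section~\ref{REDUCTION} reduces Theorem~\ref{MAIN} to a statement at a single point $x$ of a stack of finite type over $\ZZ_{(p)}$.

The closure of $x$ is the image of a proper morphism $[W/G]\to X$ with $W$ affine and $G$ solvable (Appendix~\ref{CHOW}). Direct images along this morphism are coherent, but they need not be perfect. In Section~\ref{KOSZUL} we construct a Koszul complex on a thickening of $W$ which has finite Tor-amplitude over $X$. It is equivariant only for an extension $G'$ of $G$ by a unipotent group $N$, and the cohomology of $N$ is unbounded modulo $p$.

This difficulty is overcome in Section~\ref{LEVELS}. We cut $\cO(N)$ down to a coalgebra of finite rank, and we find a complex of $G'$-modules which has bounded cohomology over that coalgebra. Section~\ref{PROOF} combines the two constructions.

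Several of the tools are borrowed. Raising a central class to a power until it survives a spectral sequence is the method of Hopkins and Smith \cite{HS98}. Killing cohomology with Steinberg modules goes back to \cite{CPSK77}, and tensoring a module in order to make it equivariant is a theme of Cline and Donkin (see \cite{PS13}). The truncation of the Koszul complex is the one in \cite[Chapter~IV]{Ser00}.

We use two standard facts throughout. If $X$ is quasi-compact with affine diagonal, then $D^+(X)$ is the bounded below derived category of quasi-coherent sheaves \cite[Theorem~C.1]{HNR19}. Moreover, cohomology commutes with filtered colimits of complexes which are uniformly bounded below.

\section{Reconstruction from perfect complexes}\label{RECONSTRUCTION}

\subsection{Tautological cocones}
Corollary~\ref{COR} follows from Theorem~\ref{MAIN} and the next lemma.

\begin{lemma}\label{COCONE}
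The conclusions of Corollary~\ref{COR} hold whenever $X$ has enough perfect complexes.
\end{lemma}

\begin{proof}
The category $\Perf_Z(X)/M$ has finite colimits, so it is filtered. Applying the hypothesis to the shifts of $M$, we see that $\colim H^i(P)\to H^i(M)$ is surjective. Now fix $P\to M$, with fiber $F$. The kernel of $H^i(P)\to H^i(M)$ is the image of $H^i(F)$. It is therefore the sum of the images of the sheaves $H^i(P')$, for morphisms $P'\to F$ with $P'\in\Perf_Z(X)$. Each of these images dies in the cone of $P'\to P$, which is again an object over $M$. This proves i).

By quasi-compactness, a single connective perfect complex covers $H^0(M)$ if this sheaf is of finite type. For ii), cover the structure sheaf of a closed substack with support $Z$. For iii), cover the top cohomology sheaf of $F$, pass to the cone, and repeat.
\end{proof}

\subsection{Proof of Theorem~\ref{TANNAKA}}
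We follow the pattern of \cite{Lur04,BHL17}. Let $\mathcal C$ be the ind-completion of $\Perf(X)$. Let $r\colon\mathcal C\to D(X)$ be the colimit functor, and let $h$ be its right adjoint. Corollary~\ref{COR}~i) says that $rh(M)\simeq M$ for $M\in D^+(X)$.

Fix $x\in X(R)$. The functor $x^*r$ preserves compact objects and its image contains a generator, and $\mathcal C$ is generated by dualizable objects. Hence its right adjoint $hx_*$ is conservative, preserves colimits and satisfies the projection formula. It follows that $D(R)$ is the category of modules in $\mathcal C$ over $A_x=h(x_*\cO)$ \cite[Proposition~5.29]{MNN17}. Consequently, for a cocontinuous symmetric monoidal functor $\Phi\colon\mathcal C\to D(R)$, the following two spaces agree:
\begin{itemize}
\item the space of $E_\infty$-$R$-algebra maps $\Phi(A_x)\to R$;
\item the space of pairs consisting of an endomorphism $\sigma$ of $\Spec R$ and a monoidal equivalence $\sigma^*x^*r\simeq\Phi$.
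\end{itemize}

Take $\Phi=y^*r$ for some $y\in X(R)$. Then $\Phi(A_x)=y^*x_*\cO$ is connective, and its $H^0$ is the coordinate ring of $\Spec R\times_X\Spec R$. The first space is thus the set of pairs $(\sigma,x\sigma\cong y)$. Passing to the fiber over $\sigma=\mathrm{id}$ proves i).

For ii), let $\Phi$ be the ind-extension of a functor which preserves connective perfect complexes. We claim that $\Phi(c)$ is connective whenever $r(c)$ is. Write $c$ as a filtered system $(P_\lambda)$. Since $\colim\tau^{>0}P_\mu=0$, for each $\lambda$ there is a $\mu$ such that $P_\lambda\to P_\mu$ factors through $\tau^{\leq0}P_\mu$. By Corollary~\ref{COR}~iii) there are morphisms
\[
P'\to\tau^{\leq0}P_\mu\qquad\text{and}\qquad P''\to P_\lambda\times_{\tau^{\leq0}P_\mu}P'
\]
from perfect complexes, with cones in $D^{\leq-1}$. Then $\Phi P''\to\Phi P_\lambda$ is surjective on $H^i$ for $i>0$, while $\Phi P''\to\Phi P_\mu$ factors through the connective complex $\Phi P'$. This proves the claim.

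Put $\phi(F)=H^0\Phi h(F)$ for a quasi-coherent sheaf $F$. This functor preserves filtered colimits, and by the claim it is right exact. Applying the claim to the fiber of $hF\otimes hF'\to h(F\otimes F')$ shows that $\phi$ is strong monoidal. Applying it to the fiber of a cover $P\to F$ shows that $\phi$ preserves coherence.

By \cite[Theorem~1.1]{HR19}, every right exact tensor functor from coherent sheaves on $X$ to finitely generated $R$-modules is the pullback along a point $x\in X(R)$. For the point given by $\phi$, the algebra $\Phi(A_x)$ is connective and its $H^0$ is the coordinate ring of $\Spec R\times_X\Spec R$. The diagonal gives an algebra map $\Phi(A_x)\to R$. Thus $\Phi\simeq(x\sigma)^*r$ for some $\sigma$. \qed

\section{Reduction to a single point}\label{REDUCTION}

\subsection{Statement of the theorem}
A bounded coherent complex is \emph{connective at} a point $x$ if its cohomology sheaves of positive degree vanish at $x$.

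\begin{dfn}
A point $x$ of a Noetherian algebraic stack $X$ is \emph{good} if it has the following property. Let $F\in\Dcoh(X)$ be connective at $x$, and suppose that the support of $F$ contains no proper generization of $x$. Then there is a morphism $K\to F$ which is surjective on $H^0$ at $x$, where $K$ is perfect, connective at $x$, and supported on the closure of $x$.
\end{dfn}

\begin{thm}\label{POINT}
Let $X$ be an algebraic stack of finite type over $\ZZ_{(p)}$ with affine diagonal. Then every point of $X$ is good.
\end{thm}

We prove this in Section~\ref{PROOF}. Here we show that it implies Theorem~\ref{MAIN}.

\subsection{Noetherian induction}
Let $Z$ be the closed subset defined by a coherent ideal $\mathfrak a$. Recall that the local cohomology of $F\in D^+(X)$ is given by $\mathrm R\Gamma_ZF=\colim_k\sRHom(\cO/\mathfrak a^k,F)$.

\begin{lemma}\label{INDUCTION}
Let $X$ be of finite type over $\ZZ$ or $\ZZ_{(p)}$, with affine diagonal. If all points of $X$ are good, then $X$ has enough perfect complexes.
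\end{lemma}

\begin{proof}
We first prove statement iii) of Corollary~\ref{COR} by Noetherian induction on $Z$. Suppose that $P\to F$ has cone $C$, and that $K\to C$ is a morphism. Then the fiber of $F\to\mathrm{cone}(K\to C)$ is an extension of $K$ by $P$. We may therefore improve an approximation by mapping objects of $\Perf_Z(X)$ to its cone.

Let $x$ be a generic point of $Z$, and let $\rho$ be the dimension of a smooth affine cover of $X$. Since $x$ is good, we can arrange that $H^i(C)$ vanishes at $x$ for all $i\geq-n-\rho$. These sheaves are then supported on a closed subset $Z'\subsetneq Z$, with ideal $\mathfrak a$. The inclusion $j$ of the complement of $Z'$ has cohomological dimension at most $\rho$, so $\mathrm Rj_*j^*C\in D^{\leq-n-1}$.

Let $t>-n$ be the top degree of $C$. Then $H^t(\mathrm R\Gamma_{Z'}C)\to H^t(C)$ is surjective. For large $k$ the morphism
\[
\tau^{\leq t}\sRHom(\cO/\mathfrak a^k,C)\to C
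\]
is thus surjective on $H^t$. Its domain is bounded, coherent and supported on $Z'$. By induction there is a $K\in\Perf_{Z'}(X)$ in degrees $\leq t$ with a morphism $K\to C$ which is surjective on $H^t$. This lowers the top degree of the cone and does not change it outside $Z'$. After finitely many steps the cone lies in $D^{\leq-n}$.

Now let $M\in D^+(X)$ be supported on a closed subset with ideal $\mathfrak a$. Write $\tau^{\leq0}M$ as a filtered union of bounded complexes $M_\lambda$ of coherent sheaves. Then $H^0(M)$ is the colimit of the sheaves $H^0\sRHom(\cO/\mathfrak a^k,M_\lambda)$. It remains to approximate the complexes $\tau^{\leq0}\sRHom(\cO/\mathfrak a^k,M_\lambda)$, which we have just done.
\end{proof}

\subsection{Gluing over the primes}

\begin{lemma}\label{GLUING}
Theorem~\ref{POINT} implies the same statement for stacks of finite type over $\ZZ$.
\end{lemma}

\begin{proof}
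Let $x$ and $F$ be given, and let $Z$ be the closure of $x$. If $x$ has characteristic $p$, take a solution on $X_{\ZZ_{(p)}}$ and spread it out to $X[1/n]$ for some $n$ prime to $p$. Since $Z\subseteq X[1/n]$, it extends by zero to $X$.

If $x$ has characteristic zero, Theorem~\ref{POINT} gives a solution $K\to F_\QQ$ on $X_\QQ$. We claim that $K'=K\oplus K[1]$ extends to an object of $\Perf_Z(X)$. This suffices, because a nonzero multiple of $K'\to K\to F_\QQ$ then extends to $X$.

Fix a prime $p$, and regard $K$ as a bounded complex on $X_{\ZZ_{(p)}}$. By Lemmas~\ref{INDUCTION} and~\ref{COCONE} it is a filtered colimit of perfect complexes $P$ supported on $Z$. A Noetherian $\QQ$-stack with affine stabilizers has finite cohomological dimension, so its perfect complexes are compact (\cite[Theorem~1.4.2]{DG13}, \cite[Theorem~2.1]{HR15}). Hence $K$ is the image of an idempotent $e$ on some $P_\QQ$. A nonzero multiple of $1-e$ extends to an endomorphism of $P$, and the cone of this endomorphism extends $K'$ to $X_{\ZZ_{(p)}}$.

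Now spread $K'$ out to some $X[1/n]$, and let $p$ divide $n$. The extension over $\ZZ_{(p)}$ spreads out to $X[1/m]$ for some $m$ prime to $p$. We can choose $m$ so that the two extensions are isomorphic over $X[1/mn]$. They glue to an extension over $X[1/n]\cup X[1/m]$. Repeating this for the finitely many missing primes proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
By \cite[Theorem~A]{Ryd23}, the stack $X$ is a filtered limit of stacks of finite type over $\ZZ$ along affine morphisms. These eventually have affine diagonal \cite[Theorem~C]{Ryd15}. Thus there is an affine morphism $f\colon X\to X_0$ to such a stack, and we may assume that $Z=f^{-1}Z_0$ for a closed subset $Z_0$. The stack $X_0$ has enough perfect complexes by Lemmas~\ref{INDUCTION} and~\ref{GLUING}. The morphisms $P\to f_*M$ which cover $H^0(f_*M)$ are adjoint to morphisms $f^*P\to M$ which cover $H^0(M)$.
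\end{proof}

\section{Equivariant Koszul complexes}\label{KOSZUL}

From now on we work over $\Lambda=\ZZ_{(p)}$. A \emph{lattice} is a comodule which is finite and free over $\Lambda$. Every comodule over a flat $\Lambda$-coalgebra is the union of its finitely generated subcomodules, and each of these is a quotient of a lattice \cite{Ser68}. In particular, any finitely many cohomology classes of a complex of comodules lie in the image of a chain map from a shifted lattice.

\subsection{Enlargements}

\begin{dfn}
A \emph{triangular group} is a smooth affine group scheme over $\Lambda$ whose generic fiber is connected and split solvable. An \emph{enlargement} of a triangular group $G$ is a homomorphism $G'\to G$ which is a composite of finitely many faithfully flat homomorphisms of triangular groups with kernel $\Ga$.
\end{dfn}

\begin{lemma}\label{ENLARGE}
Let $G$ be triangular and let $M$ be a $G$-module. Every class in $H^2(G,M)$ vanishes on some enlargement of $G$.
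\end{lemma}

\begin{proof}
A Yoneda extension which represents the class receives a map from an exact sequence of lattices $0\to V\to V_1\to V_0\to\Lambda\to0$. So the class comes from $H^2(G,V)$. A representing cocycle defines an extension of $G$ by the vector group $V$, and on this extension the cocycle is a coboundary. By the Lie--Kolchin theorem, $V$ has a $G$-stable flag with free quotients of rank one. Hence the extension is an enlargement.
\end{proof}

If $W$ is affine, the cohomology of a quasi-coherent sheaf on $[W/G]$ is the $G$-cohomology of its module of sections. The lemma therefore kills classes of degree two on $[W/G]$. We keep the same name for an object after pulling it back along an enlargement.

\subsection{Infinitesimal neighborhoods}\label{SETUP}
Let $X$ be of finite type over $\Lambda$ with affine diagonal, and fix a smooth surjection $T=\Spec R\to X$. A subscript $T$ denotes base change to $T$. Let $G$ be a triangular group acting on an affine scheme $W$ of finite type, and let $[W/G]\to X$ be a morphism. Then $Y_1=[W/G]$ is affine over $X\times BG$, and $W_T$ is an affine scheme.

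We do not know how to embed $Y_1$ in a smooth stack over $X$ in a useful way. However, each infinitesimal neighborhood in such a stack exists after an enlargement.

\begin{prop}\label{AMBIENT}
There is a closed immersion of $W_T$ into an affine space $S$ over $T$, with ideal $I$, which has the following property. After successive enlargements of $G$ there are square-zero extensions
\[
Y_1\subseteq Y_2\subseteq\cdots\subseteq Y_n=[W_n/G]
\]
over $X\times BG$, for any $n$, whose base changes to $T$ are the schemes $V(I)\subseteq V(I^2)\subseteq\cdots\subseteq V(I^n)$.
\end{prop}

\begin{proof}
Let $\LL_n$ be the cotangent complex of $Y_n$ over $X\times BG$. Square-zero extensions of $Y_n$ by a sheaf $J$ are classified by morphisms $\LL_n\to J[1]$ \cite[Theorem~1.1]{Ols06}. Nilpotent thickenings of affine schemes are affine, so each $W_n$ will be an affine scheme.

Choose a lattice $V$ of rank $a$ and a morphism $\cO\otimes V\to\tau^{\geq-1}\LL_1$ which is surjective on $H^0$. On $W_T$ it gives a surjection $\alpha\colon\cO^a\to\Omega_{W_T/T}$. A closed immersion $W_T\subseteq\mathbb A^b_T$ gives a second surjection $\beta\colon\cO^b\to\Omega_{W_T/T}$. Let $S=\mathbb A^{a+b}_T\supseteq0\times\mathbb A_T^b$, and put $E=(\cO\otimes V)\oplus\cO^b$, where the second summand maps to $\LL_1$ by zero.

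The maps $(\alpha,0)$ and $(0,\beta)$ both differ from $(\alpha,\beta)$ by an automorphism of $\cO^{a+b}$. Thus on $W_T$ the morphism $E\to\tau^{\geq-1}\LL_1$ is isomorphic to the inclusion
\[
\Omega_{S/T}|_{W_T}\to[I/I^2\to\Omega_{S/T}|_{W_T}].
\]
Its cone is therefore $J_1[1]$ for a coherent sheaf $J_1$ which pulls back to $I/I^2$. The morphism $\LL_1\to J_1[1]$ defines $Y_2$.

Suppose that $Y_n$ has been constructed for some $n\geq2$. The complex $\tau^{\geq-1}(\LL_n\dtens\cO_{Y_1})$ pulls back to
\[
[I^n/I^{n+1}\xrightarrow{\ 0\ }\Omega_{S/T}|_{W_T}].
\]
Its cohomology sheaves are thus a coherent sheaf $J_n$ in degree $-1$ and a vector bundle $E'$ in degree $0$. By Lemma~\ref{ENLARGE} we can kill its extension class in $H^2(Y_1,E'^\vee\otimes J_n)$. The complex then has a morphism to $J_n[1]$ which is the identity on $H^{-1}$, and this defines $Y_{n+1}$. On $W_T$ such a morphism is unique, because $\Ext^1(E',J_n)$ vanishes there. The extension $V(I^{n+1})$ is also classified by such a morphism, so it is the base change of $Y_{n+1}$.
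\end{proof}

\subsection{The Koszul complex}
Let $\widehat\cO$ be the $I$-adic completion of $\cO(S)$. It is flat over $R$. For a sequence $g=(g_1,\dots,g_r)$ in $\widehat\cO$, let $K(g)$ be the Koszul complex, placed in degrees $-r,\dots,0$. Its dual is $K(g)^\vee\cong K(g)[-r]$.

\begin{prop}\label{KOSZULPROP}
Let $m\geq1$. After an enlargement of $G$ there are an integer $n$ and a bounded complex $Q$ of coherent sheaves on $Y_n$ such that $Q_T$ is quasi-isomorphic over $\widehat\cO$ to $K(g)^\vee$, for some generators $g$ of $I^m\widehat\cO$. In particular, $Q$ has finite Tor-amplitude over $X$.
\end{prop}

\begin{proof}
Write $\cI$ for the ideal of $Y_1$ in its thickenings, so that $J_k=\cI^k/\cI^{k+1}$. Choose a lattice $V$, of rank $r$ say, and a surjection $\cO_{Y_1}\otimes V\to J_m$. We lift it inductively to a vector bundle $\cE$ on $Y_k$ with a surjection $\sigma\colon\cE\to\cI^m/\cI^{m+k}$.

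Lifts of $(\cE,\sigma)$ from $k$ to $k+1$ exist locally. Any two are locally isomorphic, since the map
\[
\mathcal Hom(\cE,\cE\otimes J_k)\to\mathcal Hom(\cE,J_{m+k})
\]
induced by $\sigma$ is surjective. The lifts thus form a gerbe banded by the kernel of this map. We kill its class by Lemma~\ref{ENLARGE}. Note that the rank $r$ does not change in this process.

The Koszul complex of $\bigoplus_k I^k/I^{k+1}$ on the chosen $r$ generators of degree $m$ has finitely generated homology, which is annihilated by all elements of degree $\geq m$. Hence it is exact in all sufficiently large internal degrees. Choose $n>rm$ such that it is exact in internal degrees $\geq n$, and carry out the lifting up to $k=n-m$. Let $Q_0$ be the complex
\[
\textstyle\bigwedge^r\cE/\cI^{n-rm}\to\cdots\to\cE/\cI^{n-m}\to\cO/\cI^n
\]
with differential induced by $\sigma$.

Over $T$, lift the basis of $V$ to $\cE$, and lift its image under $\sigma$ to elements $g_i\in I^m$. These generate $I^m\widehat\cO$. Let $F^k\subseteq K(g)$ be the subcomplex with terms $I^{k-jm}\bigwedge^j\widehat\cO^r$, so that $Q_{0,T}=K(g)/F^n$. The complexes $F^k/F^{k+1}$ are exact for $k\geq n$, and $K(g)$ is complete. Hence $K(g)\to Q_{0,T}$ is a quasi-isomorphism. Take $Q=Q_0[-r]$.
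\end{proof}

\section{Modules of finite level}\label{LEVELS}

\subsection{Statement of the theorem}
Let $\Gamma\to\Gamma/N$ be a faithfully flat homomorphism of smooth affine groups over $\Lambda$ whose kernel $N$ is an iterated extension of copies of $\Ga$.

\begin{dfn}
A \emph{level} is a subcoalgebra $L\subseteq\cO(N)$ which contains $1$, is a direct summand of finite rank, and is stable under inversion and under conjugation by $\Gamma$. A $\Gamma$-module \emph{has level $L$} if its $N$-coaction has coefficients in $L$.
\end{dfn}

Every finite subset of $\cO(N)$ lies in a level: take the submodule which it generates together with $1$ under translations, conjugation and inversion, and saturate. The $N$-modules of level $L$ are the modules over the algebra $A=L^\vee$. This algebra is finite and free over $\Lambda$, and its augmentation ideal is nilpotent.

Let $C\subseteq\cO(\Gamma)$ be the largest submodule of level $L$ for right translation. The morphism of schemes $\Gamma\to\Gamma/N$ has a section, so $C\cong\cO(\Gamma/N)\otimes L$ as an $N$-module. The module $C$ is stable under both translations, under inversion, and under multiplication by $\cO(\Gamma/N)$. It is thus a flat coalgebra, and its comodules are the $\Gamma$-modules of level $L$. Each such module $M$ has the standard cosimplicial resolution
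\[
M\to\cR^\bullet(M),\qquad\cR^k(M)=M\otimes C^{\otimes k}\otimes C,
\]
where $\Gamma$ acts on the last factor.

We write $D^b_L(\Gamma)$ for the bounded derived category of finitely generated $C$-comodules. It is equivalent to the category of bounded below complexes of $C$-comodules with finitely generated total cohomology.

\begin{dfn}
An object $M$ of $D^b_L(\Gamma)$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] its image in $D(A)$ lies in the thick subcategory generated by $L$; and
\item[(b)] $M\dtens\FF_p$ has no cohomology in negative degrees, and $H^0(M)\neq0$.
\end{enumerate}
\end{dfn}

An object satisfying (b) is represented by a bounded complex of lattices in degrees $\geq0$: resolve it by lattices and apply $\tau^{\geq0}$. We always choose such a representative.

\begin{thm}\label{ADMISSIBLE}
Let $G'\to G$ be an enlargement with kernel $N$, and let $L$ be a level. Then there is an admissible complex $M$ in $D^b_L(G')$, together with an equivariant chain map $\Lambda\to M$ such that $\Lambda\to M^0$ is a split injection of $\Lambda$-modules.
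\end{thm}

The obvious candidate $L$ will not do, because the action of $N$ on $L$ need not extend to $G'$.

\subsection{The additive group}

\begin{lemma}\label{STEINBERG}
Let $G$ be a smooth affine group over $\Lambda$. There is an integer $\delta$ with the following property. If $K$ is a bounded complex of $G$-modules in degrees $<-\delta$, then every class in $H^0(G,K)$ vanishes in $H^0(G,K\otimes\End V)$ for some nonzero lattice $V$.
\end{lemma}

\begin{proof}
Embed $G$ in $\GL_n$, and let $\delta$ bound the cohomological dimension of the representable morphism $BG\to B\GL_n$. By the projection formula it suffices to treat $G=\GL_n$ with $\delta=0$. We may assume that the terms of $K$ are finitely generated.

Let $V$ be the Steinberg lattice, that is, the induced module with highest weight $(p^e-1)\rho$, where $\rho=(n-1,\dots,1,0)$. Its reduction is simple, so $V$ is also a Weyl module. Let $M$ be finitely generated, and take $e$ so large that $\mu+(p^e-1)\rho$ is dominant for all weights $\mu$ of $M$. By the tensor identity and Kempf's vanishing theorem, $M\otimes V$ has a filtration whose quotients are induced modules tensored with the weight spaces of $M$. Hence $\Ext^i_G(V,M\otimes V)=0$ for $i>0$ (see \cite[II.3.18, II.4.13 and II.B.4]{Jan03}). It follows that $H^0(G,K\otimes\End V)=0$ for large $e$.
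\end{proof}

\begin{prop}\label{ADDITIVE}
Suppose that $N=\Ga$, and that $L$ consists of the polynomials of degree less than $p^e$. Then $D^b_L(\Gamma)$ contains an admissible object.
\end{prop}

\begin{proof}
Put $G=\Gamma/N$. Conjugation acts on $N$ through a character $\chi$ of $G$, since this is true on the generic fiber. The algebra $A$ is a truncated divided power algebra. With $x_i=x^{(p^i)}$ we have
\[
A=\Lambda[x_0,\dots,x_{e-1}]/(x_0^p-c_0x_1,\ \dots,\ x_{e-2}^p-c_{e-2}x_{e-1},\ x_{e-1}^p)
\]
for certain $c_i\in p\Lambda$. Thus $A$ is a graded complete intersection. In particular $L\cong A$, and condition (a) says that $M$ is perfect over $A$.

The $e$ relations define homogeneous classes $y_0,\dots,y_{e-1}$ in the second Hochschild cohomology group of $A$ over $\Lambda$. These are the usual cohomology operators \cite{AS98}. For a complex $M$ with finitely generated total cohomology, they are central in $\Ext^*_A(M,M)$, and $\Ext_A^*(M,\FF_p)$ is finitely generated over $\FF_p[y_0,\dots,y_{e-1}]$ \cite{Gul74}.

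\emph{Step 1. There is an object $M$ which satisfies \textup{(b)} and for which $M_\QQ$ is perfect over $A_\QQ$.} Take an injective resolution of the trivial $\Gamma_\QQ$-module, and pass to the largest subcomplex of level $L_\QQ$. The resolution is also injective over $N_\QQ$, so over $N_\QQ$ it is homotopy equivalent to $d/dt\colon\QQ[t]\to\QQ[t]$. The subcomplex is therefore equivalent over $A_\QQ$ to $d/dt\colon L_\QQ\to L_\QQ$. Represent it by finite dimensional modules in degrees $0$ and $1$, and choose compatible lattices.

\emph{Step 2. Let $M$ have the properties in Step~1, and let $y$ be one of the $y_i$. Then there are a nonzero $G$-lattice $V$ and a morphism
\[
v\colon M\otimes V\otimes\chi^j[-2n]\to M\otimes V
\]
in $D^b_L(\Gamma)$, with $n\geq1$, whose image in $D(A)$ is $y^n\otimes\mathrm{id}_V$.}

For a $G$-module $V$, the complex $E(V)=\Hom_\Gamma(M,\cR^\bullet(M\otimes V))$ computes $\Ext^*(M,M\otimes V)$ in the category of $C$-comodules. Its $k$-cochains are the functions on $\Gamma^k$ with values in $\Hom_\Lambda(M,M\otimes V)$ which lie in $C$ in each variable. Since $C$ is an $\cO(G)$-module, the usual cup product
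\[
(f\cup f')(g_1,\dots,g_{k+l})=\pm\bigl(f(g_1,\dots,g_k)\otimes g_1\cdots g_k\bigr)\circ f'(g_{k+1},\dots,g_{k+l})
\]
gives associative pairings $E(V)\otimes E(V')\to E(V\otimes V')$. So $E=E(\cO(G))$ is a differential graded algebra, and $G$ acts on it through the second translation action on $\cO(G)$.

The terms of $E\otimes V$ are $G$-acyclic, with invariants $E(V)$. Hence
\[
H^*(G,E\otimes V)=\Ext^*(M,M\otimes V).
\]
The module $M\otimes\cO(G)$ is induced from $N$. By Shapiro's lemma, restriction to $N$ identifies the ring $H^*(E)$ with $\Ext^*_A(M,M)$, with $G$ acting by conjugation. Since $y$ is homogeneous, it defines an invariant central class in $H^2(B)$, where $B=\bigoplus_jE\otimes\chi^j$.

Consider the multiplicative spectral sequence
\[
E_2^{s,t}=H^s(G,H^t(B))\Rightarrow H^{s+t}(G,B).
\]
Since $M_\QQ$ is perfect, some power $z$ of $y$ is annihilated by a power $p^a$ of $p$. If $z$ survives to $E_r$, then it is central in $E_r$, and
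\[
d_r(z^{p^a})=p^az^{p^a-1}d_r(z)=0.
\]
Let $\delta$ be as in Lemma~\ref{STEINBERG}. By iteration, some power $y^n$ survives to $E_{\delta+2}$. In other words, it lifts to $H^{2n}(G,\tau^{\geq2n-\delta}B)$. The obstruction to lifting this class to $H^{2n}(G,B)$ lies in
\[
H^0\bigl(G,(\tau^{<2n-\delta}B)[2n+1]\bigr).
\]
The complex appearing here is bounded and lies in degrees $<-\delta$. By Lemma~\ref{STEINBERG} the obstruction vanishes after tensoring with some $\End V$. The appropriate homogeneous component of the resulting lift is $v$.

\emph{Step 3.} The cone of $v$ again has the properties in Step~1. We can therefore apply Step~2 to $y_0,\dots,y_{e-1}$ in turn, passing to the cone each time. For the final object $M$, every $y_i$ acts nilpotently on $\Ext^*_A(M,\FF_p)$. This module is therefore finite dimensional. Since $A$ is local, $M$ is perfect over $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{ADMISSIBLE}}
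Write the enlargement as
\[
G'=G_s\to G_{s-1}\to\cdots\to G_0=G,
\]
with kernels $\Ga$, and put $\Gamma_i=G'\times_GG_i$. The subgroup $N=N\times1$ is normal in $\Gamma_i$ with quotient $G_i$, and $L$ is a level for it. We show by descending induction that $D^b_L(\Gamma_i)$ contains an admissible object. For $i=s$ we take $L$ itself, on which $(g_1,g_2)$ acts by sending $f(n)$ to $f(g_2^{-1}ng_1)$.

Let $M\in D^b_L(\Gamma_i)$ be admissible. The kernel $U\cong\Ga$ of $\Gamma_i\to\Gamma_{i-1}$ commutes with $N$, and it maps isomorphically to the kernel of $G_i\to G_{i-1}$. The terms of $M$ are finitely generated. For large $e$, the group $U$ therefore acts on them with coefficients in the space $L'$ of polynomials of degree less than $p^e$. Put $A'=L'^\vee$, and use Proposition~\ref{ADDITIVE} to choose an admissible object $M'\in D^b_{L'}(G_i)$.

Form $\cR^\bullet(M)$ with respect to the level $L\otimes L'$ of the normal subgroup $N\times U$, and let
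\[
M''=\bigl(M'\otimes\cR^\bullet(M)\bigr)^U=\Hom_{A'}\bigl(M'^\vee,\cR^\bullet(M)\bigr).
\]
This is a complex of $\Gamma_{i-1}$-modules of level $L$. The terms of $\cR^\bullet(M)$ are coinduced from $\Lambda$ as $A'$-modules, and those of $M'^\vee$ are free over $\Lambda$. Hence
\[
M''\simeq\RHom_{A'}(M'^\vee,M)\quad\text{in }D(A).
\]

The complex $M'^\vee$ is connective and perfect over $A'$. So $M''$ lies in the thick subcategory generated by $M$. It thus has finitely generated total cohomology and satisfies (a). For the same reason,
\[
M''\dtens\FF_p\simeq\RHom_{A'}(M'^\vee,M\dtens\FF_p)
\]
lies in degrees $\geq0$. Finally $H^0(M'')=\Hom_{A'}(H^0(M'^\vee),H^0(M))$. This is nonzero, because both arguments become nonzero modules over the local Artinian ring $A'_\QQ$. So $M''$ is admissible.

For $i=0$ we obtain an admissible object $M$ of $D^b_L(G')$. The $G$-lattice $V=H^0(M)^N$ is nonzero and saturated in $M^0$. The complex $M\otimes V^\vee$, together with the map $\Lambda\to V\otimes V^\vee$, has the required properties. \qed

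\section{Proof of Theorem~\ref{POINT}}\label{PROOF}

\subsection{Cohomology of finite level}
We return to the situation of Section~\ref{SETUP}, and we assume that $[W/G]\to X$ is proper and representable. We now distinguish $G$ from its enlargements. Let $G'\to G$ be an enlargement, with kernel $N$, over which $Y_n=[W_n/G']$ is defined. Let $Q$ be a bounded complex of coherent sheaves on $Y_n$ which has finite Tor-amplitude over $X$. Pushing forward along the affine morphism $W_n\to X$, we regard $Q$ as a complex of quasi-coherent sheaves on $X$ with an action of $G'$.

\begin{lemma}
The terms of $Q$ have level $L$ for all sufficiently large $L$.
\end{lemma}

\begin{proof}
We can check this over $T$. Since $N$ acts trivially on $W_T$, the coaction sends each of finitely many generators $a$ of the $R$-algebra $\cO(S)/I^n$ into $a\otimes1+I\otimes L_0$, for some level $L_0$. Every element of this algebra then has coefficients in $L_0^n$. If the generators of a finitely generated equivariant module have coefficients in $L_1$, then all its elements have coefficients in $L_0^nL_1$.
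\end{proof}

Fix such a level $L$, and let $M$ be a bounded complex of $G'$-lattices of level $L$ in degrees $\geq0$. For $F\in D^b(X)$ we define
\[
\Omega_L(Q,M;F)=\Tot\Bigl(\bigl(Q\otimes\cR^\bullet(M)\bigr)^{G'}\dtens_{\cO_X}F\Bigr)\in D^+(X).
\]
We use the same formula over $T$ for $F\in D^b(T)$.

Since $(Q\otimes C)^{G'}\cong Q$, the $k$-th term of this cosimplicial object is $(Q\dtens F)\otimes M\otimes C^{\otimes k}$. These terms are uniformly bounded below. The totalization therefore commutes with flat base change and with the colimit over $L$. In particular, $\colim_L\Omega_L(Q,\Lambda;F)$ is the standard complex for the direct image of $Q\dtens F$ along $X\times BG'\to X$. Thus
\begin{equation}\label{COLIM}
H^i(X\times BG',Q\dtens F)=\colim_LH^i\bigl(X,\Omega_L(Q,\Lambda;F)\bigr).
\end{equation}
The projection formula can fail for this direct image. Admissible coefficients restore it.

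\begin{prop}\label{PERFECT}
If $M$ is admissible, then $P=\Omega_L(Q,M;\cO_X)$ is perfect. The natural map $P\dtens F\to\Omega_L(Q,M;F)$ is an equivalence for every bounded coherent complex $F$ on $X$ or on $T$.
\end{prop}

\begin{proof}
We may work over $T$. We claim that for a finitely generated $R$-module $F$, the cohomology of $\Omega_L(Q,M;F)$ is finitely generated and lies in a finite range of degrees which does not depend on $F$.

The cohomology of $Q_T\dtens F$ lies in a fixed finite range. It consists of finitely generated equivariant $\cO(S)/I^n$-modules of level $L$. Filter these first by the powers of $I$, and then by the powers of the augmentation ideal of $A$. The quotients are finitely generated $G$-equivariant $\cO(W_T)$-modules $H$. For such a module we have
\[
\bigl(H\otimes\cR^\bullet(M)\bigr)^{G'}=\bigl(H\otimes\cR^\bullet(M)^N\bigr)^G.
\]

The terms of $\cR^\bullet(M)^N$ are flat over $\Lambda$ and induced from the trivial subgroup of $G$. This complex computes $\RHom_A(\Lambda,M)$. Since $\RHom_A(\Lambda,L)=\Lambda$, condition (a) shows that it is quasi-isomorphic to a bounded complex $V$ of $G$-lattices. The displayed complex therefore computes
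\[
\mathrm R\Gamma([W_T/G],H\otimes V).
\]
As $[W_T/G]$ is a proper algebraic space over $T$, the claim follows.

The map $P\dtens F\to\Omega_L(Q,M;F)$ is an equivalence if $F$ is perfect. By the claim, both sides raise the top degree of a bounded coherent complex by at most a constant. Approximating $F$ by truncated free resolutions over $R$, we see that the map is an equivalence for all $F\in\Dcoh(T)$. The claim now shows that $P_T$ is bounded, coherent and of finite Tor-amplitude. Hence $P$ is perfect.
\end{proof}

\subsection{Construction of the perfect complex}

\begin{proof}[Proof of Theorem~\ref{POINT}]
Let $x$ and $F$ be given, and let $Z$ be the closure of $x$. Theorem~\ref{CHOWTHM} provides a proper representable morphism $[W/G]\to X$ with image $Z$, where $W$ is affine and $G$ is triangular. Let $S$, $I$ and $\widehat\cO$ be as in Section~\ref{KOSZUL}.

Let $\xi$ be a generic point of the preimage of $Z$ in $T$, and let $\kappa$ be its residue field. The complex $F_\xi$ is connective, with cohomology of finite length. Put $\overline F=H^0(F_\xi)\otimes\kappa$. We regard a linear form $\lambda$ on $\overline F$ as a morphism $F_T\to\kappa$.

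\emph{Step 1. The choice of $Q$.} Let $c$ be the codimension of the fiber $W_\xi$ in the affine space $S_\kappa$. Choose a point $w\in W_\xi$ of codimension $c$, and let $\cO_w$ be the localization of $\widehat\cO$ at $w$. This ring is flat over $R_\xi$. Its closed fiber is regular of dimension $c$, and $I$ generates an ideal of definition of that fiber. Hence the functor
\[
\Theta=\mathrm R\Gamma_I(-\otimes_{R_\xi}\cO_w)[c]
\]
sends $\kappa$ to a nonzero module in degree zero. It is therefore t-exact on complexes with cohomology of finite length. In particular, $H^0\Theta(F_\xi)\to\Theta(\kappa)\otimes\overline F$ is surjective.

Choose a nonzero $\theta\in\Theta(\kappa)$, and lift the elements $\theta\otimes f$ to $H^0\Theta(F_\xi)$, where $f$ runs through a basis of $\overline F$. For some $m$, all these lifts come from $\Ext^c_{\cO_w}(\cO_w/I^m,F_\xi\otimes\cO_w)$. Let $G'$, $Y_n$, $Q$ and $g$ be given by Proposition~\ref{KOSZULPROP} for this $m$. We record two properties.
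\begin{enumerate}
\item[(1)] $H^i(Q_T\dtens\kappa)=0$ for $i<c$.
\item[(2)] For every $\lambda\neq0$, the map $H^c(Q_T\dtens F_T)\to H^c(Q_T\dtens\kappa)$ is nonzero.
\end{enumerate}
Property (1) holds because $I^m\cO(S_\kappa)$ contains a regular sequence of length $c$, and $\widehat\cO\otimes\kappa$ is flat over $\cO(S_\kappa)$. For (2), the maps $\widehat\cO\to K(g)\to\widehat\cO/I^m$ show that our lifts come from $H^c(K(g)^\vee\dtens F_T)_w$. At least one of them has nonzero image $\lambda(f)\theta$ in $\Theta(\kappa)$.

\emph{Step 2. An equivariant class.} The cohomology sheaves of $Q\dtens_{\cO_X}F$ are direct images of coherent sheaves on the affine scheme $W_n$. They are thus acyclic on $X$, and they are generated over $\cO_{W_n}$ by finitely many global sections. So there are a $G'$-lattice $V$ and a morphism
\[
V^\vee\to\mathrm R\Gamma(X,Q\dtens F)[c]
\]
in the derived category of $G'$-modules whose image generates the sheaf $H^c(Q\dtens F)$. Put $Q'=Q\otimes V$. The morphism corresponds to a class
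\[
\gamma\in H^c(X\times BG',Q'\dtens F).
\]
By (2), the image $\gamma_\lambda$ of $\gamma$ in $H^c(Q'_T\dtens\kappa)^{G'}$ is nonzero for every $\lambda\neq0$.

\emph{Step 3. Passage to finite level.} By \eqref{COLIM}, the class $\gamma$ comes from $H^c(X,\Omega_L(Q',\Lambda;F))$ for some level $L$. Let $\Lambda\to M$ be as in Theorem~\ref{ADMISSIBLE} for this level, and put $P=\Omega_L(Q',M;\cO_X)$. By Proposition~\ref{PERFECT} the complex $P$ is perfect, and our class maps to
\[
H^c\bigl(X,\Omega_L(Q',M;F)\bigr)=H^c(X,P\dtens F).
\]
This gives a morphism $K\to F$ from the perfect complex $K=(P[c])^\vee$. Like $Q$, the complex $K$ is supported on $Z$.

The field $\kappa$ is a localization of a finitely generated $R$-module, so Proposition~\ref{PERFECT} also gives $P_T\dtens\kappa\simeq\Omega_L(Q',M;\kappa)$. By (1) this complex lies in degrees $\geq c$. Thus $K$ is connective at $x$. Moreover,
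\[
H^c(P_T\dtens\kappa)=\bigl(H^c(Q'_T\dtens\kappa)\otimes_\kappa H^0(M\otimes\kappa)\bigr)^{G'}.
\]
Under this identification, the composite $K_T\to F_T\xrightarrow{\lambda}\kappa$ is the image of $\gamma_\lambda$ under $\kappa\to H^0(M\otimes\kappa)$. The latter map is injective, so the composite is nonzero for every $\lambda\neq0$. By Nakayama's lemma, $H^0(K_\xi)\to H^0(F_\xi)$ is surjective.
\end{proof}

\appendix

\section{A Chow lemma}\label{CHOW}

\subsection{Statement and proof}
We need the following form of Chow's lemma, and we include a proof for lack of a reference. Its last step is an argument of Totaro \cite{Tot04}.

\begin{thm}\label{CHOWTHM}
Let $Z$ be a reduced irreducible algebraic stack of finite type over $\Lambda$ with affine diagonal. Then there is a proper representable surjection $[W/G]\to Z$, where $G$ is triangular and $W$ is an affine scheme of finite type.
\end{thm}

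\begin{proof}
Let $T\to Z$ be a smooth surjection from an affine scheme, and let $\mathcal A$ be the direct image of $\cO_T$. This is a flat $\cO_Z$-algebra of finite type. Its pullback to any reduced Noetherian stack is therefore torsion free.

\emph{Step 1. Two modifications.} Choose a nonzero coherent subsheaf $\mathcal G\subseteq\mathcal A$ which generates the algebra. It is locally free, of rank $n$ say, on a dense open substack. Let $Z_1$ be the reduced closure of this open substack in the Grassmannian of rank $n$ quotients of $\mathcal G$, and let $E$ be the tautological quotient. Write $T_1$ and $\mathcal A_1$ for the pullbacks of $T$ and $\mathcal A$ to $Z_1$. Since $\mathcal A_1$ is torsion free, we obtain a surjection $\Sym E\to\mathcal A_1$.

The line bundle $\det E$ is very ample on $T_1$ relative to the affine scheme $T$. We can therefore choose finitely many
\begin{itemize}
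\item sections $s_i$ of $\det E$ on $T_1$ which define an immersion $T_1\to\mathbb P^k_\Lambda$;
\item sections $e_j$ which generate $E$ on $T_1$; and
\item generators $u_l$ of the $\Lambda$-algebra $\cO(T\times_ZT)$.
\end{itemize}
They give global sections of $\det E\otimes\mathcal A_1$, of $E\otimes\mathcal A_1$ and of $\mathcal A_1\otimes\mathcal A_1$.

Let $\mathcal K_1$ and $\mathcal Q_1$ be the kernel and the image of $\Sym^{\leq d}E\to\mathcal A_1$. For large $d$, the sheaf $\mathcal K_1$ generates the ideal of $T_1$ in $\Spec\Sym E$, and the chosen sections lift when $\mathcal A_1$ is replaced by $\mathcal Q_1$. The quotient $\mathcal Q_1$ defines a section of a Grassmannian of $\Sym^{\leq d}E$ over a dense open substack of $Z_1$. Let $Z_2$ be its reduced closure, with tautological sequence
\[
0\to\mathcal K\to\Sym^{\leq d}E\to\mathcal Q\to0.
\]
By torsion freeness, $\mathcal K$ contains the image of $\mathcal K_1$ and maps to zero in the pullback of $\mathcal A$. So $\mathcal K$ generates the ideal of $T\times_ZZ_2$. The morphism $Z_2\to Z$ is proper, representable and surjective.

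\emph{Step 2. A monomorphism.} Let $\mathcal M$ be the stack of tuples $(E,\mathcal K,s_i,e_j,u_l)$. Here $E$ is a bundle of rank $n$, $\mathcal K\subseteq\Sym^{\leq d}E$ is a subbundle of the given rank with quotient $\mathcal Q$, and the remaining entries are sections of $\det E\otimes\mathcal Q$, $E\otimes\mathcal Q$ and $\mathcal Q\otimes\mathcal Q$. We claim that the classifying morphism $\mu\colon Z_2\to\mathcal M$ is a monomorphism.

Let $z,z'$ be points of $Z_2$ with values in a scheme $S$, and let $T_z,T_{z'}$ be the corresponding smooth covers of $S$. An isomorphism $\phi\colon\mu(z)\to\mu(z')$ respects $\mathcal K$, so it induces an isomorphism $\phi_T\colon T_z\to T_{z'}$. Since $\phi$ respects the $s_i$, this isomorphism commutes with the maps to $T_1$. Since $\phi$ respects the $u_l$, it is also compatible with the maps from $T_z\times_ST_z$ and $T_{z'}\times_ST_{z'}$ to $T_1\times_{Z_1}T_1$.

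By descent, $\phi_T$ is induced by a unique isomorphism $\psi$ between the images of $z$ and $z'$ in $Z_1$. The isomorphisms which $\psi$ and $\phi$ induce on $E$ agree, because both respect the generators $e_j$ over $T_z$. Hence $\psi$ respects $\mathcal K$, and it is the unique isomorphism $z\to z'$ lying over $\phi$. This proves the claim.

By Zariski's main theorem, $\mu$ is quasi-affine. The stack $\mathcal M$ is a vector bundle over the quotient of a Grassmannian by $\GL_n$. Passing to the punctured Pl\"ucker cone, we find that $Z_2=[W_0/G_0]$, where $G_0=\GL_n\times\Gm$ and $W_0$ is quasi-affine.

\emph{Step 3. Passage to an affine scheme.} The reduced ideal $\mathfrak b$ of the complement of $W_0$ in $\Spec\cO(W_0)$ is $G_0$-stable, since $G_0$ is smooth. Choose a lattice $V$ of rank $r$ and an equivariant map $V\to\mathfrak b$ whose image has no common zero on $W_0$. Then $W_0\to V^\vee\smallsetminus0$ is affine.

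Let $G_1\subseteq\GL_r$ be the stabilizer of the first basis vector, so that $[(\mathbb A^r\smallsetminus0)/\GL_r]=BG_1$. We obtain an affine morphism $Z_2\to B(G_0\times G_1)$. Let $G\subseteq G_0\times G_1$ be the subgroup of upper triangular matrices. It is triangular, and the quotient is a product of flag varieties. The base change of $Z_2$ along $BG\to B(G_0\times G_1)$ is the required stack $[W/G]$.
\end{proof}

\end{document}
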